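# Spin-Wave Line Shape of the Two-Dimensional Easy-Axis Heisenberg Model at Low Temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the transverse dynamic correlation function of the classical easy-axis Heisenberg ferromagnet on the square lattice as $T\to0$. Starting from the Gibbs measure and the exact equations of motion, we prove that the spin-wave line is a Lorentzian of half-width $T^2\Gamma_q$, with $\Gamma_q>0$ given by four-wave scattering. Its center is the frequency of the self-consistent harmonic approximation (SCHA) plus an explicit shift of order $T^2$. The result holds for every positive anisotropy and for any fixed number of lifetimes. It is uniform in the wavevector and in the size of a large system, and it uses no closure assumption.

PACS numbers: 75.10.Hk; 75.30.Ds; 75.40.Gb

## I. INTRODUCTION

An easy axis allows a two-dimensional ferromagnet to order, and it supports domain walls and droplets as well as spin waves. Gouvêa *et al.* [1] compared the SCHA with spin-dynamics simulations and concluded that spin waves explain the dynamics far below the transition. Their theory gives lines of zero width and has no error estimate.

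Line widths have long been calculated by perturbation theory or from a Boltzmann equation. This work goes back to Dyson [2] and Harris [3], and has recently been applied to easy-axis monolayers [4]. It predicts widths of order $T^2$, but does not control the omitted terms over a lifetime.

Proofs are available for other systems. Lukkarinen and Spohn [5] derived the damping of equilibrium correlations for the lattice nonlinear Schrödinger equation, and Madsen, Nam, Spohn and Tran [6] did so for lattice fermions. Both theorems require dimension at least four and a sufficiently small fraction of a lifetime. Deng and Hani [7] reach long kinetic times for the continuum Schrödinger equation in dimension at least three, with Gaussian data in a box whose size is tied to the coupling. On the square lattice the dispersive hypotheses of Refs. [5,6] fail. Moreover, the two-wave band is flat at the zone corner, where bound pairs form [8]. We therefore ask whether damped spin waves do describe the exact two-dimensional dynamics.

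We consider unit spins on a periodic $L\times L$ lattice, $L$ even, with

$$H=-\sum_{\langle xy\rangle}\left(J\,\mathbf S_x\cdot\mathbf S_y+K S^3_xS^3_y\right),\qquad \dot{\mathbf S}_x=-\mathbf S_x\times\frac{\partial H}{\partial\mathbf S_x},\tag{1}$$

where $J,K>0$. Brackets denote the zero-field Gibbs average, and

$$C(q,t)=\sum_xe^{-iq\cdot x}\langle S^1_x(t)S^1_0(0)\rangle .$$

We shall prove that, for $|t|$ up to any fixed multiple of $T^{-2}$,

$$C(q,t)=\frac{T}{\omega_q}e^{-T^2\Gamma_q|t|}\cos\left[(E_q+T^2\,\mathrm{Re}\,\Pi_q)t\right]+o(T).\tag{2}$$

Here $\omega_q$ and $E_q$ are the harmonic and SCHA frequencies, and $\Pi_q,\Gamma_q$ are given by Eq. (15). The rate is the one expected from the golden rule. What is new is the proof that it governs the exact dynamics.

Our method is to construct an approximate resolvent of the Liouville operator. We use the Wick polynomials of the interacting measure, as in Ref. [9]. Solving a generator equation degree by degree, with loops replaced by a diagonal operator, follows an idea used for the stochastic Burgers equation [10]. Damped propagators appear in Ref. [11], and cutoffs near degenerate momenta in Ref. [5].

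Section II contains the static estimates. The resolvent is constructed in Section III, the line shape is obtained in Section IV, and Section V gives our conclusions.

## II. STATIC PROPERTIES

### A. Self-consistent harmonic approximation and the spin-wave field

Momentum integrals are normalized averages over the Brillouin zone. Put $\Delta=J+K$, $\gamma_k=\frac12(\cos k^1+\cos k^2)$ and $\omega_k=4\Delta-4J\gamma_k$. The SCHA equations of Ref. [1] can be written

$$E_k=(1-\beta)\omega_k+4\eta(J-\Delta\gamma_k),\qquad\beta=T\!\int\!\frac{1}{E},\quad\eta=T\!\int\!\frac{\gamma}{E}.\tag{3}$$

For small $T$ we take the unique solution near $\omega$.

The operator $\mathcal L=i\,d/dt$ is self-adjoint in $L^2$ of the Gibbs measure. Let $\vartheta$ be a smooth odd function equal to 1 on $[\frac12,1]$, and define

$$\psi_x^\sigma=\frac{S_x^1+i\sigma\vartheta(S_x^3)S^2_x}{\sqrt{2T}},\qquad\sigma=\pm .$$

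We call $\sigma$ the charge and write $\psi=\psi^+$ and $\alpha=(x,\sigma)$. The field is invariant under the rotation by $\pi$ about the first axis, which exchanges the two ordered phases. No phase has to be selected.

If $S^3$ has one sign and modulus above $\frac12$ at $x$ and its neighbors, Eq. (1) gives

$$\mathcal L\psi_x=\sum_{y\sim x}(\Delta\psi_xZ_y-JZ_x\psi_y),\qquad Z=\sqrt{1-2T|\psi|^2}.$$

Let $P_x^+$ be the polynomial obtained on replacing $Z$ by $1-T|\psi|^2-\frac12T^2|\psi|^4$, and let $P_x^-=-\overline{P_x^+}$. For all configurations, define $r_\alpha$ by

$$\mathcal L\psi_\alpha=P_\alpha(\psi)+r_\alpha .\tag{4}$$

In momentum space the linear part of $P^\sigma$ is $\sigma\omega_k\psi_k^\sigma$. The cubic part is $\sigma T\int v\,\psi^\sigma_{k_1}\psi^\sigma_{k_2}\psi^{-\sigma}_{k_3}$, where $k_1+k_2+k_3=k$ and

$$v(k_1,k_2,k_3)=-2\left[\Delta\gamma_{k_1+k_3}+\Delta\gamma_{k_2+k_3}-J\gamma_{k_1}-J\gamma_{k_2}\right].\tag{5}$$

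Throughout, $L\ge T^{-\nu}$ with a fixed $\nu>2$. All products will have $O(\log\log T^{-1})$ factors. We write $X\lesssim Y$, or $X=O^*(Y)$, when

$$|X|\le\exp[C(\log\log T^{-1})^C]\,Y.$$

The prefactor is smaller than any power of $1/T$. It absorbs logarithms and all the combinatorial factors below, including those accumulated in $O(\log\log T^{-1})$ induction steps. A quantity is *negligible* if it is $O(e^{-c\log^2T})$. Constants $C,c>0$ never depend on $T$ or $L$. We set $\ell=|\log T|^3$.

### B. Equal-time correlations

*Large deviations.* The energy of a bond above the ground state is

$$e_{xy}=\tfrac J2|\mathbf S_x-\mathbf S_y|^2+K(1-S_x^3S_y^3).$$

The chessboard estimate [12] bounds the average of a nonnegative plaquette function by the $L^2$-th root of the average of the product of its mirror images. For $e^{e_{xy}/2T}$ that product is at most $e^{\sum e/T}$. Restricting all spins to a cap of radius $\sqrt T$ shows that $\int e^{-\sum e/T}\ge(cT)^{L^2}$. Hence

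$$\langle e^{e_{xy}/2T}\rangle\le C/T.\tag{6}$$

Outside an event of negligible probability, the spins in a box of polynomial size therefore lie near a single pole, with $\psi\lesssim1$ and $r\lesssim T^3$. On the exceptional event these variables are bounded by powers of $1/T$. Rotation about the third axis now shows that a product of fields in such a box has negligible average unless its total charge is zero.

*Clustering.* By a local variable we mean $T^{-3}r_\alpha$, or a monomial of bounded degree in the fields at a site and its neighbors. Let $f$ be a product of local variables, and let $\mathcal U$ be the set of sites within distance $\log^2T$ of its support. Condition on the spins outside $\mathcal U$. By (6) we may also require each component of $\mathcal U\cup\partial\mathcal U$ to lie in one polar cap of small fixed radius $a$. By symmetry it suffices to treat northern caps.

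Use $(S^1,S^2)$ as coordinates, and include the Jacobian in the energy. The Hessian at one site is at least $4\Delta-O(a^2+T)$. The mixed Hessian with a neighbor has norm at most $J+O(a^2)$. By the Brascamp–Lieb inequality [13], the conditional mean of a 1-Lipschitz function of one spin is Lipschitz in each neighbor, with the ratio of these two numbers as constant. Since $J<\Delta$, the four constants add up to some $\theta<1$.

Under this condition, Dobrushin's comparison theorem [14] bounds the influence of the boundary on the mean of $f$ by $C\theta^{\log^2T}$ times the sum of the Lipschitz constants of $f$. This is negligible. Moments of separated groups thus factorize, and

$$\text{a joint cumulant of local variables is }\lesssim1,\text{ and is negligible if its diameter exceeds }\ell.\tag{7}$$

*Gaussian approximation.* Integration by parts gives

$$\langle\dot f f'\rangle=T\langle\{f,f'\}\rangle,\qquad\{f,f'\}=\sum_x\mathbf S_x\cdot(\nabla_xf\times\nabla_xf').\tag{8}$$

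For a monomial $f$ in the fields, this reads $\langle(\mathcal L\psi_x)f\rangle=\langle Z_x\,\partial f/\partial\bar\psi_x\rangle$, up to a negligible error. Thus

$$\langle(\omega\psi)_xf\rangle=\langle\partial f/\partial\bar\psi_x\rangle+O^*(T).$$

The kernel of $\omega^{-1}$ is summable. Induction on the degree shows that all our moments and cumulants are within $O^*(T)$ of those of the complex Gaussian field with covariance $\omega^{-1}$.

*Long distances.* Expand the Boltzmann factor in powers of the couplings. Moments on the sphere are sums over pairings, with positive weights independent of the components. Each term of $\langle S_0^jS_x^j\rangle$ therefore consists of closed loops and one path from $0$ to $x$ (compare Ref. [15]). Each step of the path carries $J$ if $j=1$ and $\Delta$ if $j=3$. Since $\langle S^3_0S^3_x\rangle\le1$,

$$0\le\langle S^1_0S^1_x\rangle\le(J/\Delta)^{|x|},\qquad |C(q,t)|\le C(q,0)=O(T).\tag{9}$$

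The last bound uses the Gaussian approximation for $|x|\le\ell$.

### C. Renormalized frequency

Let $\varepsilon_k$ be the Fourier transform of $\langle\partial P^+_x/\partial\psi_y\rangle$. Put $I_0=\int1/\omega$ and $I_1=\int\gamma/\omega$. Differentiating $P$ shows that $\varepsilon$ has exactly the form (3), with real parameters

$$\beta'=T\langle|\psi_x|^2\rangle+T^2I_0^2+O^*(T^3),\qquad\eta'=T\langle\psi_x\bar\psi_y\rangle+2T^2I_0I_1+O^*(T^3),$$

where $y\sim x$. Equation (8) applied to $\psi_x$ and $\bar\psi_y$, together with the Gaussian approximation of the cubic term, shows that the covariance is $(1-TI_0)\varepsilon^{-1}+O^*(T^2)$. Thus, up to $O^*(T^3)$,

$$\beta'=T\!\int\!\frac1\varepsilon,\qquad\eta'=T\!\int\!\frac\gamma\varepsilon+T^2I_0I_1 .$$

Comparison with (3) gives

$$\varepsilon_k=E_k+4T^2I_0I_1(J-\Delta\gamma_k)+O^*(T^3).\tag{10}$$

### D. Densities of states

Both $\omega$ and $\varepsilon$ are affine functions of $\gamma$, so the following bounds hold for either. Shifting $k$ by $Q=(\pi,\pi)$ reverses the sign of $\gamma$, so they also hold for any choice of charges. Below, $h$ is a smooth function, and $C_h$ depends on finitely many of its derivatives.

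*One wave.* The Bessel bound $|J_n(u)|\le C|u|^{-1/3}$ gives

$$\sup_x\left|\int h(k)e^{ik\cdot x-iu\varepsilon_k}\right|\le C_h(1+|u|)^{-2/3}.\tag{11}$$

*Two waves.* For a pair of total momentum $p$, put $p'=p-Q$ if the charges are equal and $p'=p$ otherwise. At fixed $p$ the pair energy is a constant plus two cosines of the relative momentum $\kappa$, with amplitudes proportional to $a_\mu=|\sin(p'_\mu/2)|$. Its characteristic function $\phi(u)$ is bounded by $C\prod_\mu(1+|u|a_\mu)^{-1/2}$.

Esseen's inequality bounds the measure of any energy interval of length $s$ by $Cs\int_0^{1/s}|\phi|$. This measure is therefore

$$\le C(s/|p'|)^{1/2},\qquad\text{and also}\quad\lesssim s\,w(p)\quad\text{if }s\ge T^2,\tag{12}$$

where $w(p)=\prod_\mu(a_\mu+T^2)^{-1/2}$. We note that

$$\int w^2\lesssim1,\qquad\int_{\text{any disc of radius }\delta}w\le C\delta.\tag{13}$$

*Three waves.* Uniformly in the fixed total momentum $k$,

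$$\left|\int dk_1dk_2\,h\,e^{-iu(\varepsilon_{k_1}+\varepsilon_{k_2}-\varepsilon_{k_3})}\right|\le C_h(1+|u|)^{-6/5}.\tag{14}$$

To see this, expand $h$ in a Fourier series. Each term factorizes over the two directions. After rescaling $u$ and integrating over the relative momentum, a factor has the form

$$\int_{-\pi}^{\pi}dp\,J_n(2u\cos\tfrac p2)\,e^{in'p/2-iu\cos(k-p)} .$$

We may take $u\ge1$, and all constants below grow polynomially in $n,n'$. The region $\cos\frac p2<u^{-1/5}$ contributes $O(u^{-3/5})$, because $J_n(s)=O(s^{-1/2})$. Elsewhere we use

$$J_n(s)=s^{-1/2}\sum_\pm c_\pm e^{\pm is}+O(s^{-3/2}).$$

The leading amplitudes have size and variation $O(u^{-2/5})$. The derivatives of orders two to five of the phases $\pm2\cos\frac p2-\cos(k-p)$ never vanish together, so van der Corput's lemma gains $u^{-1/5}$. Each direction gives $u^{-3/5}$, which proves (14). In particular, the energy of three waves has a bounded density.

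Write $\omega_j=\omega_{k_j}$ and $d=\omega_1+\omega_2-\omega_3-\omega_k$. By (14), the expression $\int h/(d-i0)=i\int_0^\infty du\int he^{-iud}$ is finite and continuous in $k$. With $v'=v+d/2$, define

$$\Pi_k=-2\int dk_1dk_2\,\frac{vv'(\omega_1+\omega_2-\omega_3)}{\omega_1\omega_2\omega_3\,(d-i0)},\qquad\Gamma_k=-\mathrm{Im}\,\Pi_k=2\pi\omega_k\int dk_1dk_2\,\frac{v^2\,\delta(d)}{\omega_1\omega_2\omega_3}.\tag{15}$$

We have $\Gamma_k>0$ for every $k$. Indeed, $d=0$ on the set $k_1=k$, $k_3=-k_2$, and $\nabla d\ne0$ at almost every point of this set. The mean of $v$ over it is $-\omega_k/2\neq0$.

## III. DYNAMIC CORRELATION FUNCTIONS

### A. Equations of motion for Wick polynomials

Consider polynomials in commuting variables $X_\alpha$, now with $x\in\mathbb Z^2$. A homogeneous polynomial of degree $n$ represents $n$ waves and has a symmetric coefficient function $F$. We use the Fock norm

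$$\|F\|^2=n!\sum_{\sigma_1,\dots,\sigma_n}\int|F|^2\prod_j\frac{dk_j}{\omega_{k_j}},$$

with different degrees orthogonal. A linear map $W$ to functions of the spins is defined by the generating function

$$We^{s\cdot X}=e_s:=e^{s\cdot\psi}/\langle e^{s\cdot\psi}\rangle .$$

We apply $W$ only to polynomials supported in $|x|\le3\lambda$, where $\lambda=T^{-\nu}/10$.

Expanding $\log\langle e_se_{s'}\rangle$ shows that $\langle\overline{WF}\,WG\rangle$ is a sum of products of cumulants, each containing variables from both factors. By (7), every such kernel has row and column sums $\lesssim1$ in our box. Schur's test and the Gaussian approximation give

$$\langle\overline{WF}\,WG\rangle=(F,G)+O^*(T)\|F\|\|G\|.\tag{16}$$

Let $\langle f\rangle_s=\langle fe_s\rangle$. Stationarity gives $\sum_\alpha s_\alpha\langle\mathcal L\psi_\alpha\rangle_s=0$, so

$$\mathcal Le_s=\sum_\alpha s_\alpha\big(P_\alpha-\langle P_\alpha\rangle_s+r_\alpha-\langle r_\alpha\rangle_s\big)e_s .$$

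Leibniz's rule, applied to $P(\partial_s)[\langle e^{s\cdot\psi}\rangle e_s]$, gives $Pe_s=W[\langle P(\psi+X)\rangle_se^{s\cdot X}]$. The polynomial part of $\mathcal L$ is therefore represented by

$$\mathbb L=\sum_\alpha\langle P_\alpha(\psi+X)-P_\alpha(\psi)\rangle_s\,s_\alpha\Big|_{s=\partial/\partial X},\tag{17}$$

with the derivatives placed on the right. Its coefficients are cumulants, from which we discard the negligible ones.

The terms $(r_\alpha-\langle r_\alpha\rangle_s)e_s$ generate Wick polynomials in which $r_\alpha$ counts as one variable. The same Schur estimate applies to them, and

$$\|\mathcal LWF-W\mathbb LF\|\lesssim T^3\|F\|.\tag{18}$$

Call an operator *local of type $a\to b$* if it replaces $a\ge1$ waves by $b\ge1$ waves through a translation-invariant kernel $\lesssim e^{-\mathrm{diam}/\ell}$. Such an operator has norm $\lesssim1$. Every term of (17) has at least one input and one output, and the Gaussian approximation gives

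$$\mathbb L=\sum_j\sigma_j\varepsilon_{k_j}+T(A+V+B)+T^2(A'+V').\tag{19}$$

The five operators are local:

- $A$ has type $1\to3$ and vertex $\sigma v$.
- $V$ and $B$ have types $2\to2$ and $3\to1$. They arise by contracting one or two fields of the cubic term with further input waves, using the covariance $\omega^{-1}$.
- $A'$ contains the types $1\to3$ and $1\to5$.
- Every term of $V'$ has at least two inputs.

We need two explicit kernels. First, $V=\sum_{i<j}V_{ij}$ conserves the charges and total momentum of a pair. For the process $(k,k')\to(l,l')$ its kernel is

$$\sigma\,v(l,l',-k)\left(\frac1{\omega_k}+\frac1{\omega_{k'}}\right)\quad\text{for charges }(\sigma,\sigma),$$
$$\frac{2v(l,-k',l')}{\omega_{k'}}-\frac{2v(l',-k,l)}{\omega_k}\quad\text{for charges }(+,-).\tag{20}$$

Second, let $B$ act on $X^+_{k_1}X^+_{k_2}X^-_{k_3}$. Since $v(k,-k_3,-k_2)=v'$ and $v(-k_1,-k_2,k)=v$, the three choices of $\alpha$ in (17) give the vertex

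$$v_B=\frac{2[v'(\omega_1+\omega_2)-v\omega_3]}{\omega_1\omega_2\omega_3}.$$

The bracket equals $v'(\omega_1+\omega_2-\omega_3)+d\omega_3/2$. The loop formed by $A$ and $B$ is thus

$$\Sigma_k:=-\int\frac{vv_B}{d-i0}=\Pi_k-\int\frac{v}{\omega_1\omega_2}=\Pi_k-4I_0I_1(J-\Delta\gamma_k).$$

The last term cancels the correction in (10):

$$\varepsilon_k+T^2\Sigma_k=E_k+T^2\Pi_k+O^*(T^3).\tag{21}$$

For negative charge the loop is $-\overline{\Sigma_k}$. On several waves, $\Sigma$ and $\Gamma$ denote the sums of their one-wave values.

### B. Approximate resolvent

Fix $\zeta$ with $b=\mathrm{Im}\,\zeta\ge1$, and a large integer $M$. Choose an even trigonometric polynomial $\tilde\Sigma$, independent of $T$, with

$$|\tilde\Sigma-\Sigma|\le1/M,\qquad\tilde\Gamma:=-\mathrm{Im}\,\tilde\Sigma\ge\Gamma>0.$$

Each derivative of $e^{-is\tilde\Sigma_k}$ is bounded uniformly in $s\ge0$. This factor may therefore be included in the amplitudes of (11) and (14).

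To end the construction we raise the damping at high degree. Put

$$b_m=b\quad(m\le M),\qquad b_{M+j}=bM^{(3/2)^j}\quad(j\ge1),$$

and $\zeta_m=\mathrm{Re}\,\zeta+ib_m$. Let $m_*$ be the first index with $b_m\ge T^{-5/4}$. Then $m_*=O(\log\log T^{-1})$ and $T^2b_{m_*}\le T^{1/8}$.

Call a pair *slow* if $|p'|<\delta:=T^{19/20}$. Write $A=A^\sharp+A^\flat$, where $A^\sharp$ retains only those triples of new waves that contain no slow pair. Let $\varepsilon_{\rm tot}$ be $\varepsilon$ at the total momentum, which all our operators conserve. Set

$$D=\sum_j\sigma_j\varepsilon_{k_j}-\varepsilon_{\rm tot},\qquad\Lambda=D+T^2\tilde\Sigma,$$
$$R_m=(\Lambda-T^2\zeta_m)^{-1}=i\int_0^\infty e^{-iu(\Lambda-T^2\zeta_m)}du .$$

For a source $X_g=\sum_xg(x)X^+_x$ with $\sum|g|^2=1$, define

$$F_0=(\tilde\Sigma-\zeta)^{-1}X_g,\qquad F_m=-TR_mA^\sharp F_{m-1},\qquad\Phi=\sum_{m=0}^{m_*}F_m .\tag{22}$$

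With $\mathbb M=T^{-2}(\mathbb L-\varepsilon_{\rm tot})-\zeta$, substitution gives

$$\mathbb M\Phi=X_g+\rho+A'\Phi+T^{-1}V\Phi+T^{-1}A^\flat\Phi,\tag{23}$$

$$\rho=\sum_m(\zeta_m-\zeta)F_m+\sum_{m<m_*}(T^{-1}BF_{m+1}-\tilde\Sigma F_m)+(T^{-1}A^\sharp-\tilde\Sigma)F_{m_*}+V'\Phi .$$

We show in Sections III.C–E that $\rho$ is small. The other three errors are removed in Sections III.F–G.

The vector $F_m$ is a symmetrized sum of $\lesssim1$ terms, one for each ordered tree of $m$ splittings. Except in Section III.E, we estimate one labeled term at a time in the unweighted $L^2$ norm. This costs only factors $\lesssim1$.

### C. Encounters of two waves

Let $D_r$ be the value of $D$ after the $r$th splitting. A tree term obeys

$$|F_m|\lesssim|\hat g|\prod_{r=1}^mf(D_r),\qquad f(D)=\frac{T}{|D|+T^2}.$$

Since the three-wave density is bounded, integrating $f(D_r)^2$ over the two free momenta of vertex $r$ gives $O(1)$. Integration from the last vertex to the first gives

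$$\|F_m\|\lesssim1,\qquad\|\mathbf 1_{|D|>s}F_m\|^2\lesssim T^2/s.\tag{24}$$

For two waves $i,j$, define

$$\|F\|_{ij}^2=\int dp\,dk_{\rm rest}\left(\int d\kappa\,|F(k_i=\kappa,\,k_j=p-\kappa,\,k_{\rm rest})|\right)^2 .$$

The restriction of $F$ to any fixed value of $x_i-x_j$ has norm at most $\|F\|_{ij}$. Hence a local operator $Y$ with at least two inputs satisfies $\|YF\|\lesssim\max_{ij}\|F\|_{ij}$. We claim that

$$\|F_m\|_{ij}\lesssim T,\qquad\|\mathbf 1_{(ij)\ \rm slow}F_m\|_{ij}\lesssim T\delta^{1/2}.\tag{25}$$

Let $r_0$ be the vertex where the lines leading to $i$ and $j$ separate. As its variables, take the total momentum $p_0$ of those two lines and the momentum $\kappa$ of one of them. At every other vertex on the path from $i$ to $j$, use the two outgoing momenta that leave the path. Varying $\kappa$ then changes only $k_i$ and $k_j$ among the final momenta, and keeps their sum fixed.

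The squared seminorm is bounded by an integral of $\prod_rf(D_r(\kappa))f(D_r(\kappa'))$, which we again perform from the last vertex to the first. Each vertex after $r_0$ gives $O(1)$ by the Schwarz inequality. By (12) and (13), vertex $r_0$ gives

$$\int dp_0\left(\int d\kappa\,f\right)^2\lesssim T^2\int w^2\lesssim T^2 .$$

The earlier vertices give $O(1)$ each. This proves the first bound.

If $r_0$ is the only vertex on the path, $A^\sharp$ prevents $(ij)$ from being slow. Otherwise consider the latest vertex on the path. Slowness confines the sum of its two variables to a disc of radius $\delta$. By (12) and (13), its factor improves to $O^*(\delta)$. This proves the second bound.

### D. Encounters of three waves

Let $Y$ be local of type $3\to1$, absorbing three specified waves. Let $\Lambda_Y$ be the sum of their one-wave terms in $\Lambda$. We prove by induction on $m$ that

$$\|Ye^{-is\Lambda_Y}F_m\|\lesssim T\left[(1+s)^{-1/5}+T^{1/3}\right],\qquad s\ge0.\tag{26}$$

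The Schwarz inequality and (12)–(14) give

$$\|Y|R_m|^{1/2}\|\lesssim1,\qquad\||R_m|^{1/2}A^\sharp\|\lesssim1,\qquad\||R_m|^{1/2}A^\flat\|\lesssim\delta^{1/2}.\tag{27}$$

We may thus replace the last $A^\sharp$ in $F_m$ by $A$, at a cost $T\delta^{1/2}\le T^{4/3}$. Now insert the time integral for $R_m$. Call the three waves from the last splitting *new* and the others *old*. There are three cases.

*(i) $Y$ absorbs the three new waves.* By (14), the result is

$$\lesssim T\int_0^\infty(1+s+u)^{-6/5}du\lesssim T(1+s)^{-1/5}.$$

*(ii) $Y$ absorbs both new and old waves.* We work in position space. The one-wave propagator $\mathcal G_u(x)$ has $\ell^2$ norm at most 1, and supremum at most $C(1+u)^{-2/3}$ by (11). At least one new wave is not absorbed. Its propagation is a contraction and can be omitted, after which its position records that of the parent. Different parent positions then contribute orthogonally.

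If one new wave is absorbed, its propagator is a multiplier of size $(1+u)^{-2/3}$. The two absorbed old waves must be close, which gives a factor $T$ by (25).

If two new waves are absorbed, their propagators form a multiplier depending on the separation of the parent and the absorbed old wave. Its $\ell^2$ norm is $\lesssim(1+u)^{-2/3}$. By (25), each value of that separation has amplitude $\lesssim T$.

In both situations the result is

$$\lesssim T^2\int_0^\infty e^{-T^2u}(1+u)^{-2/3}du\lesssim T^{4/3}.$$

*(iii) $Y$ absorbs three old waves.* The result has the form $T\int du\,e^{-iu\Lambda_{\rm new}}AG(u)$, with

$$\|G(u)\|\le e^{-T^2u}\|Ye^{-i(s+u)\Lambda_Y}F_{m-1}\|.$$

In its squared norm, integration over the new momenta gives a kernel bounded by $C(1+|u-u'|)^{-6/5}$. This kernel is integrable, so the norm is $\lesssim T(\int\|G(u)\|^2du)^{1/2}$. By the induction hypothesis this is $\lesssim T^{4/3}$.

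Only case (i) occurs for $m=1$, so (26) is proved. The argument also shows that, at $s=0$, all cases except (i) contribute $O^*(T^{4/3})$.

In case (i), $T^{-1}YF_m$ is $F_{m-1}$ multiplied by a loop

$$-i\int_0^\infty du\int vv_Y\,e^{-iu(\sigma d+\xi)},\qquad|\xi|\lesssim|D|+T^{1/8},\quad\mathrm{Im}\,\xi\le0,$$

where $D$ refers to $F_{m-1}$. Both the inner integral and its value for $\xi=0$ are $\lesssim(1+u)^{-6/5}$. Their difference is also $\lesssim u\sup|\xi|$. Setting $\xi=0$ therefore changes the loop by $\lesssim\sup|\xi|^{1/11}$. By (24) we may assume $|D|\le T$.

Take $Y=B$, and then the Fock adjoint $Y=A^*$, whose vertex is $2\omega_kv/(\omega_1\omega_2\omega_3)$. We obtain

$$T^{-1}BF_m=\Sigma F_{m-1}+O^*(T^c),\qquad T^{-1}A^*F_m=\Sigma'F_{m-1}+O^*(T^c).\tag{28}$$

Here $\Sigma'$ is a sum of one-wave multipliers, and $\mathrm{Im}\,\Sigma'=-\Gamma$ by (15).

### E. Convergence of the expansion

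Here we use the exact Fock norm. The symbol $o(1)$ refers to $T\to0$ at fixed $M$ and $\zeta$, and the constants $C,C_b$ do not depend on $M$.

Pair the equation $(\Lambda-T^2\zeta_m)F_m=-TA^\sharp F_{m-1}$ with $F_m$ and take the imaginary part. By (27) we may replace $A^\sharp$ by $A$. With $j_m=(F_m,\tilde\Gamma F_m)$, Eq. (28) gives the balance

$$j_m+b_m\|F_m\|^2=(F_{m-1},\Gamma F_{m-1})+o(1)\le j_{m-1}+o(1).$$

Also $j_m\le(2m+1)\Gamma_*\|F_m\|^2$, where $\Gamma_*=1+\max_k\Gamma_k$. Iteration yields

$$\|F_m\|^2\le C_b(1+m)^{-b/2\Gamma_*}+o(1),\qquad m\le M.\tag{29}$$

For $m>M$ a cruder bound suffices. The integral of $|R_m|^2$ over the new momenta is at most $C/(T^2b_m)$, since their contribution to $T^2\tilde\Sigma$ is $O(T^2)$. The choice of the parent and the factorial in the norm each cost $Cm^2$. Thus

$$\|F_m\|^2\le Cm^4\|F_{m-1}\|^2/b_m.$$

For large $M$ we have $C(M+i)^4\le M^{4i+5}$. Since $\sum_{i=1}^j(3/2)^i=3(3/2)^j-3$, it follows that

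$$b_{M+j}^2\|F_{M+j}\|^2\le b^2\|F_M\|^2M^{3+9j^2-(3/2)^j}.$$

Hence $\sum_{m>M}b_m\|F_m\|\le bM^{a_0}\|F_M\|$, with an absolute constant $a_0$.

From now on let $b>b_0:=4\Gamma_*(a_0+3)$. Then (29) gives

$$\sum_{m>M}b_m\|F_m\|\le C_bM^{-3}+o(1),\qquad\sum_m(2m+1)\|F_m\|\le C_b+o(1).$$

In particular, $\|F_{m_*}\|=O(T^{5/4})$.

These bounds control the four terms of $\rho$. The first is at most $C_bM^{-3}+o(1)$. The second is at most $C_b/M+o(1)$, by (28) and the choice of $\tilde\Sigma$. The third is $O^*(T^{1/4})$, and the fourth is $O^*(T)$ by (25). Therefore

$$\|\rho\|\le C_b/M+o(1).\tag{30}$$

### F. Errors removed by time averaging

The last three terms of (23) need not be small in norm. Call $G$ *removable* if

$$G=\mathbb MG'+G'',\qquad\|G'\|+\|G''\|\lesssim T^c .$$

Let $G(u)=e^{-iu\Theta}G$ be a uniformly bounded evolution. Integration by parts gives

$$G=\bar G+\Theta G^\natural,\qquad\bar G=\frac1t\int_0^tG(u)\,du,\qquad G^\natural=i\int_0^t\left(1-\frac ut\right)G(u)\,du .$$

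We may therefore take

$$G'=T^2G^\natural,\qquad G''=\bar G-(\mathbb L-\varepsilon_{\rm tot}-T^2\zeta-\Theta)G^\natural .\tag{31}$$

For $\Theta=D$, the last term is $\lesssim Tt\|G\|$, and $|\bar G|\le\min(1,2/t|D|)\,|G|$.

First let $G=AF$ or $A'F$. The bounded three-wave density gives $\|\bar G\|\lesssim t^{-1/2}\|F\|$. With $t=T^{-2/3}$, both parts of $G''$ are $\lesssim T^{1/3}\|F\|$. Thus

$$AF\text{ and }A'F\text{ are removable whenever }\|F\|\lesssim T^{-3/10}.\tag{32}$$

This disposes of $A'\Phi$.

Next let $G=T^{-1}V_{ij}F_m$. By (25), its norm is $\lesssim1$, and the part where $(ij)$ is slow has norm $\lesssim\delta^{1/2}$. On the rest, use $|V_{ij}F_m|\le C\int|F_m|\,d\kappa$ and integrate over the outgoing relative momentum. Equation (12) gives $\|\bar G\|^2\lesssim(t\delta)^{-1/2}$. The choice $t=T^{-39/40}$ shows that $T^{-1}V\Phi$ is removable.

### G. Slow pairs

It remains to treat $T^{-1}A^\flat F_m$. The region where two of the new pairs are slow contributes $\lesssim\delta^2/T$. It suffices, then, to consider the term $G$ in which a specified new pair $(ij)$ is slow. Its norm is $\lesssim\delta/T=T^{-1/20}$. We use (31) with $t=T^{-5/4}$. Over this time the interaction within the pair must be retained.

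*Opposite charges.* The kernel (20) vanishes at $p=0$, so $V_{ij}=O(\delta)$ on the slow region. We take $\Theta=D$. By (12),

$$\|\bar G\|^2\lesssim T^{-2}\int_{|p'|<\delta}(t|p'|)^{-1/2}dp'\lesssim T^{1/20}.$$

*Equal charges.* Write $k_i=\kappa+p'/2$ and $k_j=Q-\kappa+p'/2$, and let $k$ be the parent momentum. By (24), we may restrict $F_m$ to $|D|\le T^{3/2}$, changing $G$ by $O^*(T^{1/5})$. After the splitting,

$$D=\sigma\,p'\cdot(\nabla\varepsilon_\kappa-\nabla\varepsilon_k)+O(T^{3/2}).$$

Let $\varphi_\mu(\kappa)=\sin\kappa^\mu$, regarded as vectors in $L^2(d\kappa/\omega_\kappa\omega_{Q-\kappa})$. Equations (5) and (20) give

$$v=-2\Delta\sum_\mu\sin k^\mu\,\varphi_\mu+O(\delta),\qquad V_{ij}=-16\sigma\Delta^2U+O(\delta),$$

where $U=\sum_\mu|\varphi_\mu)(\varphi_\mu|$. Dropping the $O(\delta)$ term of $v$ changes $G$ by $O^*(\delta^2/T)$. At fixed $p'$, $k$ and old momenta, we choose the self-adjoint operator

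$$\Theta=\sigma\left[p'\cdot(\nabla\varepsilon_\kappa-\nabla\varepsilon_k)-16\Delta^2TU\right].$$

This operator may have bound states. We control them by spectral averaging [16], using $|p'|$ to vary the coupling. Fix the direction of $p'$, and write $\Theta=\sigma|p'|(\Theta_0-yU)$ with $y=16\Delta^2T/|p'|$. For $s>0$, the $2\times2$ matrix

$$N_y=\big(\varphi_\mu,(\Theta_0-yU-is)^{-1}\varphi_{\mu'}\big)$$

satisfies $N_y=(N_0^{-1}-y)^{-1}$. Both eigenvalues of $N_0^{-1}$ lie in the lower half-plane, so

$$\int_{-\infty}^\infty\mathrm{Im}\,\mathrm{Tr}\,N_y\,dy=2\pi .$$

On a shell $a<|p'|\le2a$, choose $s=1/(ta)$. By the spectral theorem, the time average of $e^{-iu\Theta}\varphi_\mu$ has squared norm at most $Cs\,\mathrm{Im}\,\mathrm{Tr}\,N_y$. Since $|p'|\,d|p'|\le Ca^3T^{-1}|dy|$, the shell contributes at most $Ca^2/(Tt)$. Summing over dyadic shells gives

$$\|\bar G\|^2\lesssim T^{-2}\delta^2/(Tt)=T^{3/20}.$$

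*The last term of (31).* In both cases $\Theta$ differs from $D+TV_{ij}$ by $O(T^{3/2})$ on the region considered. This difference and the terms of order $T^2$ contribute $\lesssim tT^{3/2}\|G\|\lesssim T^{1/5}$.

Every term of $B$ or of $V-V_{ij}$ involves an input pair $(a,a')$ other than $(i,j)$. We claim that $\|G(u)\|_{aa'}\lesssim\delta^2/T$.

Suppose first that the two pairs share a wave. Slowness confines the integration variable in the seminorm to a disc of radius $\delta$. The Schwarz inequality gives $\|G(u)\|_{aa'}\lesssim\delta\|G\|$, as claimed.

Suppose next that they are disjoint. At all times, the norm of $G(u)$ in the relative momentum of $(ij)$ is at most $CT^{-1}\mathbf 1_{|p'|<\delta}|F_m|$. At fixed $p'$, the momentum of the third new wave is a translate of the parent momentum. Minkowski's inequality and (25) therefore give $\|G(u)\|_{aa'}\lesssim\delta\le\delta^2/T$.

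These terms thus contribute $\lesssim t\delta^2=T^{13/20}$. The only term left is $A(TG^\natural)$. Since $\|TG^\natural\|\lesssim T^{-3/10}$, it is removable by (32). Hence $T^{-1}A^\flat\Phi$ is removable.

Subtracting all the corrections $G'$ from $\Phi$, we obtain a vector $\Phi'$ with

$$\|\Phi'-\Phi\|=o(1),\qquad\|\mathbb M\Phi'-X_g\|\le C_b/M+o(1).\tag{33}$$

The map $g\mapsto\Phi'$ is linear, has norm $\lesssim1$, and conserves total momentum. All bounds are uniform in $L$ and in the normalized source $g$.

## IV. DYNAMIC CORRELATIONS: RESULTS

### A. Wave packets

Take $g(x)=e^{-iq\cdot x}\lambda^{-1}g_0(x/\lambda)$, where $g_0$ is real, smooth and supported in the unit disc, and $\sum|g|^2=1$. Then $\|(\varepsilon-\varepsilon_q)g\|=O(1/\lambda)$. By linearity and momentum conservation, replacing $\varepsilon_{\rm tot}$ by $\varepsilon_q$ in (33) costs $O^*(T^{-2}/\lambda)=o(1)$.

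Multiply the coefficients of $\Phi'$ by $\chi(\max_j|x_j|/\lambda)$, where $\chi$ decreases linearly from 1 to 0 between the arguments 1 and 2. The commutators of this cutoff with $\mathbb L$ and with the weights in the Fock norm are $O^*(1/\lambda)$. The cutoff leaves $X_g$ unchanged, so it too costs only $o(1)$.

We can now apply $W$. With $\psi(g)=\sum_xg(x)\psi_x$, Eqs. (16), (18) and (33) give

$$\left\|\left[T^{-2}(\mathcal L-\varepsilon_q)-\zeta\right]W\chi\Phi'-\psi(g)\right\|\le C_b/M+o(1).$$

The exact resolvent has norm at most $1/b$, because $\mathcal L$ is self-adjoint. Moreover, by (16),

$$\langle\overline{\psi(g)}\,W\chi\Phi'\rangle=(X_g,F_0)+o(1)=\frac{1}{\omega_q(\tilde\Sigma_q-\zeta)}+o(1).$$

Let $\mu_T$ be the spectral measure of $T^{-2}(\mathcal L-\varepsilon_q)$ in the vector $\psi(g)$. Letting first $T\to0$ and then $M\to\infty$, we find

$$\int\frac{\mu_T(ds)}{s-\zeta}-\frac1{\omega_q(\Sigma_q-\zeta)}\longrightarrow0\qquad(\mathrm{Im}\,\zeta>b_0),\tag{34}$$

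uniformly in $q$ and $L$. The mass of $\mu_T$ is $1/\omega_q+o(1)$, again by (16).

A Stieltjes transform is determined by its values on an open set. Along any sequence with $T\to0$ and $q$ convergent, $\mu_T$ therefore converges weakly to a Lorentzian with mass $1/\omega_q$, center $\mathrm{Re}\,\Sigma_q$ and half-width $\Gamma_q$. Its Fourier transform then converges uniformly on every bounded interval. This is why no restriction to short kinetic times appears.

Using (21), the continuity of $\Sigma$ and the compactness of the zone, we obtain for every $\tau<\infty$

$$\langle\overline{\psi(g)}\,e^{-it\mathcal L}\psi(g)\rangle=\omega_q^{-1}e^{-i(E_q+T^2\mathrm{Re}\,\Pi_q)t-T^2\Gamma_q|t|}+o(1),\tag{35}$$

uniformly in $q$, $L$ and $|t|\le\tau T^{-2}$.

### B. Fixed wavevector

We have $S^1=\sqrt{T/2}\,(\psi^++\psi^-)$. Up to a mass $o(1)$, the packet formed from $\psi^+$ has its $\mathcal L$-spectrum on the positive axis. By complex conjugation, the packet formed from $\psi^-$ has its spectrum on the negative axis. Their cross correlations are thus $o(1)$ at all times. By (35), the right side of (2) gives the correlation of the $S^1$ packet, which is

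$$\sum_xe^{-iq\cdot x}\,h(x/\lambda)\,\langle S^1_x(t)S^1_0\rangle .$$

Here $h$, the autocorrelation of the envelope, is smooth and $h(0)=1$.

It remains to remove $h$. Gronwall's inequality applied to (1) gives the usual propagation bound [17]

$$|\partial\mathbf S_x(t)/\partial\mathbf S_0|\le e^{C|t|-|x|}.$$

By (8), this also bounds the time derivative of $\langle S_x^1(t)S_0^1\rangle$. Together with (9), it shows that the sites with $|x|>\lambda_0:=C_\tau T^{-2}$ make a negligible total contribution.

Cut off $1-h(x/\lambda)$ smoothly beyond $\lambda_0$. The result is a smooth bump of width $\lambda_0$ and height $O(\lambda_0/\lambda)$, so the mean modulus of its Fourier transform is $O(\lambda_0/\lambda)$. By (9), its convolution with $C(\cdot,t)$ is $O(T\lambda_0/\lambda)=o(T)$. We have proved the following result.

**Theorem.** *Fix $J,K>0$, $\nu>2$ and $\tau<\infty$. Let $E_q$ be given by (3), and $\Pi_q$ and $\Gamma_q>0$ by (15). Then*

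$$\lim_{T\to0}\ \sup_{\substack{L\ge T^{-\nu}\\ L\ \rm even}}\ \sup_q\ \sup_{|t|\le\tau T^{-2}}\left|\frac{\omega_q}{T}C(q,t)-e^{-T^2\Gamma_q|t|}\cos\left[(E_q+T^2\,\mathrm{Re}\,\Pi_q)t\right]\right|=0,$$

*where $q$ ranges over all wavevectors of the lattice.*

In frequency space, the peak of $(2\pi)^{-1}\int C(q,t)e^{i\omega t}dt$ at positive $\omega$ has the form

$$\frac{T}{2\pi\omega_q}\,\frac{T^2\Gamma_q}{(\omega-E_q-T^2\,\mathrm{Re}\,\Pi_q)^2+T^4\Gamma_q^2},$$

in the sense of weak convergence on the frequency scale $T^2$. This peak and its mirror image carry all but a vanishing fraction of the transverse intensity.

## V. CONCLUSIONS

For transverse correlations, the conclusion drawn from simulations in Ref. [1] is exact as $T\to0$. Domain walls and droplets are present in the Gibbs measure we have used, yet they contribute nothing to the limiting intensity, width or shift of the line. The theorem also gives the range of the SCHA. Its undamped oscillation is accurate for $|t|\ll T^{-2}$, and fails at times of order $T^{-2}$ for every wavevector. On that scale it must be replaced by Eq. (2).

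In comparison with the equilibrium damping theorems of Refs. [5,6], the result holds in two dimensions and for any fixed number of lifetimes. It includes the zone-corner pairs, whose interaction is treated to all orders.

The limit is taken at fixed $K>0$, and we give no rate of convergence. We have not treated the longitudinal correlations or temperatures near the transition, where Ref. [1] suggests that other excitations become important.
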